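\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\R{{\mathbb R}}
\def\N{{\mathbb N}}
\def\T{{\mathbb T}}
\def\Op{{\rm Op}}
\def\vol{{\rm vol}}
\def\Sp{{\rm Sp}}
\def\e{{\rm e}}
\def\Re{{\rm Re}\,}
\def\supp{{\rm supp}\,}
\def\Gin{\Gamma_{\rm in}}
\def\Gout{\Gamma_{\rm out}}

\begin{document}
\title[]{Reflection law and quantum ergodicity for sub-Laplacians\\ on contact manifolds with boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how the Schr\"odinger waves of a Dirichlet sub-Laplacian are reflected when the Reeb flow carries them to the boundary of a smooth domain in a contact three-manifold. The law is nonlocal: the energy slides along the characteristic foliation of the boundary and re-enters the domain at another point, instantaneously and in the same Landau level. This defines a volume-preserving flow, and we prove that its ergodicity implies quantum ergodicity of the Dirichlet eigenfunctions. No convexity is assumed and characteristic boundary points are allowed.
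\end{abstract}

\subjclass[2020]{58J51, 35H20, 53C17, 35Q40}
\keywords{Sub-Laplacians, Dirichlet problem, semi-classical measures, quantum ergodicity, Reeb flow, edge states.}

\maketitle

\tableofcontents

\section{Introduction}\label{intro}

Let $M$ be a closed manifold of dimension three, endowed with an oriented contact distribution~$D$, a metric $g$ on $D$ and a smooth positive density $dx$. Let $\theta$ be the contact form for which $d\theta|_D$ is the area form of $g$, let $Z$ be its Reeb vector field, and let $\vol=|\theta\wedge d\theta|$ be the Popp volume. We fix a non-empty domain with smooth boundary,
$$
\Omega=\{\rho>0\}\subset M,\qquad \rho\in C^\infty(M),\qquad d\rho\neq0\ \mbox{ on }\ \partial\Omega=\{\rho=0\},
$$
and denote by
$$
L=-{\rm div}\,\nabla
$$
the sub-Laplacian on $L^2(\Omega,dx)$ with Dirichlet condition. Here $\nabla$ is the horizontal gradient. Let $(\varphi_j)_{j\geq1}$ be an orthonormal basis of eigenfunctions of $L$, with eigenvalues $\lambda_1\leq\lambda_2\leq\cdots$. Our subject is the behaviour of the densities $|\varphi_j|^2dx$ as $j\to\infty$ and, more generally, that of the time-averaged densities of high-frequency solutions of $i\partial_tu=Lu$.

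When there is no boundary, the relevant dynamics is the flow of $Z$. When there is one, an orbit of $Z$ may reach $\partial\Omega$, and at that point there is no second Reeb direction along which it could bounce. We shall prove that it is continued as follows. Let $W$ be the section of $D$ defined by
\begin{equation}\label{eq:W}
\iota_Wd\theta=d\rho-(Z\rho)\,\theta .
\end{equation}
It is tangent to $\partial\Omega$, where it directs the characteristic foliation $D\cap T\partial\Omega$. For $x\in\partial\Omega$, we set
\begin{equation}\label{eq:h}
\gamma_x(s)=\e^{sW}x,\qquad h_x(s)=\int_0^s(Z\rho)(\gamma_x(s'))\,ds'.
\end{equation}
If a Reeb orbit reaches $x$ transversally, then $h_x(s)<0$ for small $s>0$. We let the orbit restart, without delay, from the point
\begin{equation}\label{eq:beta}
\beta(x)=\gamma_x(S(x)),\qquad\mbox{where $S(x)$ is the first positive zero of $h_x$}.
\end{equation}
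We call the resulting flow the {\it Reeb billiard} of $\Omega$. For every smooth domain it is defined almost everywhere, for all times, and it preserves $\vol$ (Proposition~\ref{prop:billiard}). Our analysis leads to the following theorem.

\begin{theorem}\label{theo:QE}
Assume that the Reeb billiard of $\Omega$ is ergodic. Then there is a set $\mathcal J$ of integers of density one such that, for all $a\in C(\overline\Omega)$,
$$
\lim_{\mathcal J\ni j\to\infty}\int_\Omega a\,|\varphi_j|^2dx=\frac1{\vol(\Omega)}\int_\Omega a\,d\vol .
$$
If the $\varphi_j$ are real-valued, then $\mathcal J$ can be chosen so that moreover
$$
\lim_{\mathcal J\ni j\to\infty}(A\varphi_j,\varphi_j)=\frac1{2\,\vol(\Omega)}\int_\Omega\big(a(x,\theta_x)+a(x,-\theta_x)\big)\,d\vol(x)
$$
for every classical pseudodifferential operator $A$ of order $0$, with principal symbol $a$, whose kernel is compactly supported in $\Omega\times\Omega$.
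\end{theorem}

On the unit tangent bundle of a planar table, the Reeb billiard turns out to be the ordinary billiard flow (Section~\ref{sec:examples}). Sinai's ergodic theorem for dispersing billiards \cite{Sinai,CM} therefore gives explicit examples.

\begin{corollary}\label{cor:Sinai}
Let $\mathcal T$ be the flat torus $\T^2$ minus a non-empty finite union of disjoint closed convex obstacles, whose boundaries are smooth and have positive curvature. Then every orthonormal basis of Dirichlet eigenfunctions of
$$
-\partial_\phi^2-(-\sin\phi\,\partial_{q_1}+\cos\phi\,\partial_{q_2})^2\qquad\mbox{on}\quad\mathcal T_q\times{\mathbb S}^1_\phi
$$
has a subsequence of density one which equidistributes with respect to $dq\,d\phi$.
\end{corollary}

Two features deserve comment. First, the reflection is nonlocal: the distance from $x$ to $\beta(x)$ does not shrink with the wavelength. A wave of energy $\eps^{-2}$ in a fixed Landau level drifts along $Z$ with a speed of order one. On meeting the boundary it becomes an edge state, whose speed is of order $\eps^{-1}$, so that the time spent along the boundary disappears in the limit. Second, the map~$\beta$ depends only on $\theta$ and $\Omega$, although the speed of the edge states depends on the metric and on the Landau level.

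\medskip

For the Laplace--Beltrami operator, quantum ergodicity was proved on closed manifolds in \cite{Shn,Zel,CdV}. It was extended to domains with boundary by G\'erard and Leichtnam~\cite{GL} and by Zelditch and Zworski~\cite{ZZ}. For sub-Laplacians, the first result is due to Colin de Verdi\`ere, Hillairet and Tr\'elat~\cite{CHT}, and it is the case $\Omega=M$ of Theorem~\ref{theo:QE}. They also ask what invariance properties quantum limits have on the characteristic cone in more general geometries. Quantum ergodicity has since been obtained for quasi-contact four-manifolds by Savale~\cite{Savale} and for contact metric manifolds by Benedetto~\cite{Ben}, and finer results in dimension three are given in~\cite{AR}. All these works concern closed manifolds. To our knowledge, the sub-Riemannian counterpart of \cite{GL,ZZ} has remained open, and the flow whose ergodicity should be assumed had not been identified. The sub-Riemannian billiards of~\cite{DP} reflect geodesics and form a different dynamical system. The Grushin problems of \cite{BS,LS} have a Dirichlet boundary, but the operator is elliptic near it.

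The mechanism behind \eqref{eq:beta} has a precedent in the theory of strong planar magnetic fields. Edge states are classical there, see for instance~\cite{DBP}. In his work on spectral asymptotics, Ivrii~\cite{Ivrii} describes drifting trajectories which hit the boundary, hop along it, and may later be torn away from it.

\medskip

We deduce Theorem~\ref{theo:QE} from a transport theorem (Theorem~\ref{theo:transport}), which holds for all bounded families of solutions of the Schr\"odinger equation and requires no dynamical assumption. Its proof is built on an idea of Fermanian Kammerer and Fischer~\cite{FF}, developed by them on groups of Heisenberg type. They view the symbol of the sub-Laplacian as a harmonic oscillator, split time-averaged semi-classical measures along its eigenspaces, and correct the observables so that a slow drift emerges at the second order. We bring this idea to the boundary in three steps.
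\begin{enumerate}
\item Over the boundary, the operator-valued symbol is a harmonic oscillator on a half-line. Its eigenvalues are simple, and this allows us to isolate one Landau level along the whole arc from $x$ to $\beta(x)$ by a scalar tangential cut-off.
\item The corrected observables are realized as contact vector fields. They are compatible with the Dirichlet condition when they are tangent to $\partial\Omega$, and this tangency is a transport equation along the characteristic foliation.
\item Contact vector fields which are not tangent to $\partial\Omega$ bound the normal derivative, through a Rellich identity as in~\cite{GL}. We use this bound to show that no mass is held on the arc.
\end{enumerate}
Let us mention that a dilation vector field serves as a multiplier, for a purpose related to (2), in~\cite{LS}. We do not treat other boundary conditions, nor higher dimensions, where the eigenvalues of the boundary symbol may cross.

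\medskip

Section~\ref{sec:main} describes the Reeb billiard and states the transport theorem. Section~\ref{sec:symbol} is devoted to the operator-valued symbol. The transport theorem is proved in Section~\ref{sec:proof} and Theorem~\ref{theo:QE} in Section~\ref{sec:QE}. Two auxiliary statements are proved in the appendices.

\section{Main results}\label{sec:main}

\subsection{Notations and known facts}\label{sec:known}

We write $D_t=-i\partial_t$, and similarly for the other variables, and $\N=\{0,1,\dots\}$. The cometric is denoted by $g^*$, so that $|\nabla v|^2=g^*(dv,d\bar v)$. The operator $L$ is the Friedrichs extension from $C_c^\infty(\Omega)$. A point of $\partial\Omega$ is {\it characteristic} if $D=T\partial\Omega$ there, or equivalently if $W$ vanishes there.

We shall use the following classical results.
\begin{itemize}
\item The Dirichlet eigenfunctions are smooth in $\Omega$, and smooth up to the boundary near every non-characteristic point \cite{KN,Der}.
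\item For the sub-Riemannian distance $d$, balls of small radius $R$ have volume comparable to $R^4$, and $d(x,\e^{zZ}x)^2\geq c|z|$ for small $z$, see~\cite{NSW}.
\item The Dirichlet heat kernel $p^\Omega_t$ is dominated by the heat kernel of $M$, so that by~\cite{JSC}
\begin{equation}\label{eq:heat}
0\leq p^\Omega_t(x,x')\leq Ct^{-2}\exp\big(-c\,d(x,x')^2/t\big),\qquad 0<t\leq1 .
\end{equation}
\end{itemize}
The bound \eqref{eq:heat}, and the min-max principle applied to functions supported in disjoint balls, give
\begin{equation}\label{eq:Weyl}
C^{-1}\lambda^2\leq\#\{j:\ \lambda_j\leq\lambda\}\leq C\lambda^2\qquad\mbox{for large }\lambda .
\end{equation}
The exact asymptotics are in~\cite{Met}; we shall not need them.

\subsection{The Reeb billiard}

Let $\Gin$ be the set of points $x\in\partial\Omega$ such that $Z\rho(x)<0$, the zero $S(x)$ in \eqref{eq:beta} exists, and $Z\rho(\beta(x))>0$. We set $\Gout=\beta(\Gin)$ and
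$$
\widetilde\Omega=(\Omega\cup\Gin\cup\Gout)\big/\big(x\sim\beta(x)\big).
$$
The common image of $\Gin$ and $\Gout$ in $\widetilde\Omega$ is denoted by $\Gamma$. Near a point of $\Gamma$ we use the {\it collar coordinates} $(b,z)$, with $b\in\Gin$ and $z$ small. They represent the point $\e^{zZ}b$ if $z\leq0$, and the point $\e^{zZ}\beta(b)$ if $z\geq0$.

\begin{proposition}\label{prop:billiard}
\begin{enumerate}
\item The sets $\Gin$ and $\Gout$ are open and of full measure in $\partial\Omega\cap\{Z\rho<0\}$ and $\partial\Omega\cap\{Z\rho>0\}$ respectively. The map $\beta$ is a diffeomorphism between them, and it preserves the pull-back of $\theta$ to $\partial\Omega$.
\item The collar coordinates make $\widetilde\Omega$ a smooth manifold without boundary, on which $Z$ is a smooth vector field and $\vol$ is a smooth invariant density.
\item Almost every orbit of $Z$ in $\widetilde\Omega$ is defined for all times.
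\end{enumerate}
\end{proposition}

The proof is in Appendix~\ref{app:billiard}. The Reeb billiard is, by definition, the flow of $Z$ on $\widetilde\Omega$. It does not depend on the choice of $\rho$.

The law \eqref{eq:beta} has a symplectic meaning. In the symplectic cone $\{\zeta\theta_x:\zeta>0\}$, the hypersurface lying over $\partial\Omega$ has characteristic lines directed by $W+(Z\rho)\zeta\partial_\zeta$. The map $\beta$ follows such a line from one intersection with the energy surface $\{\zeta=1\}$ to the next. This is the usual way of attaching a billiard to a pair of hypersurfaces~\cite{Mel}. The difference with the Riemannian case is that these lines need not stay in one cotangent fibre.

\subsection{Two examples}\label{sec:examples}

\subsubsection{The unit tangent bundle of a table}
Let $M=\T^2_q\times{\mathbb S}^1_\phi$, with the orthonormal frame formed by $\partial_\phi$ and $X_\perp=-\sin\phi\,\partial_{q_1}+\cos\phi\,\partial_{q_2}$. Then
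$$
\theta=\cos\phi\,dq_1+\sin\phi\,dq_2,\qquad Z=\cos\phi\,\partial_{q_1}+\sin\phi\,\partial_{q_2},\qquad d\vol=dq\,d\phi .
$$
Let $\Omega=\mathcal T\times{\mathbb S}^1$, and let $\rho=\rho(q)$ be the signed distance to $\partial\mathcal T$ near the boundary. Equation~\eqref{eq:W} gives $W=(X_\perp\rho)\partial_\phi$. If $\alpha$ is the angle from the inner normal to the direction $\phi$, then $Z\rho=\cos\alpha$ and $W=-\sin\alpha\,\partial_\alpha$. Starting from an angle $\alpha_0$ with $\cos\alpha_0<0$ and $\sin\alpha_0\neq0$, we find
$$
h_x(s)=-\log\frac{\sin\alpha(s)}{\sin\alpha_0}.
$$
Hence $\beta$ keeps $q$ and $\sin\alpha$ and reverses $\cos\alpha$: it is the specular reflection. For the tables of Corollary~\ref{cor:Sinai} the billiard flow is ergodic \cite{Sinai,CM}, so that the corollary follows from Theorem~\ref{theo:QE}.

\subsubsection{A ball in the Heisenberg group}
Bounded domains of the Heisenberg group embed in its compact quotients, so they fit in our setting. In cylindrical coordinates $(R,\phi,z)$ we have $\theta=dz-\frac12R^2d\phi$ and $Z=\partial_z$. Let $\Omega=\{R^2+z^2<1\}$. On $\partial\Omega$ minus the poles,
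$$
\theta=\tfrac12(1-z^2)\,dy,\qquad y=2\,{\rm artanh}\,z-\phi .
$$
Since $\beta$ preserves each leaf $\{y={\rm const}\}$ and the form $\theta$, we obtain
$$
\beta(R,\phi,z)=(R,\ \phi-4\,{\rm artanh}\,z,\ -z),\qquad0<z<1 .
$$
A wave which reaches the upper hemisphere thus reappears at once on the lower one, after a rotation.

\subsection{Semi-classical measures and the reflection law}

Let $(u_0^\eps)_{\eps>0}$ be a bounded family in $L^2(\Omega)$ and let $u^\eps(t)=\e^{-itL}u_0^\eps$. In view of Section~\ref{sec:QE}, we allow all functions to take their values in~$\ell^2$. Operators then act componentwise, and quadratic expressions are summed over the components.

At energy $\eps^{-2}$, the oscillations transverse to $D$ have frequency at most of order $\eps^{-2}$. We therefore use the ordinary semi-classical calculus on $\R\times\Omega$ with the parameter $\hbar=\eps^2$. Along a sequence $\eps\to0$, there is a positive Radon measure $\mu$ on $T^*(\R\times\Omega)$ such that
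$$
\big(\Op_\hbar(a)u^\eps,u^\eps\big)_{L^2(\R\times\Omega)}\longrightarrow\int a\,d\mu,\qquad a\in C_c^\infty(T^*(\R\times\Omega)),
$$
see \cite[Chapter~5]{Zw}. It has finite mass over bounded time intervals. We denote by $E$ the symbol of~$-\hbar D_t$. For $\vartheta\in C_c^\infty(\R)$, the family $\vartheta(\eps^2L)u^\eps=\vartheta(-\hbar D_t)u^\eps$ has the measure $|\vartheta(E)|^2\mu$, and $\hbar\nabla$ applied to this family is $O(\eps)$. Hence $\mu$ is carried by the covectors $-E\,dt+\zeta\theta_x$ with $E\geq0$, and we view it as a measure in the variables $(t,x,\zeta,E)$.

For $n\in\N$, let $\mu_n^\pm$ be the restriction of $\mu$ to the set $\{E=\pm(2n+1)\zeta>0\}$. We regard it as a measure in $(t,x,E)$, and we extend it to $\R\times\widetilde\Omega\times(0,\infty)$ by giving no mass to $\Gamma$.

\begin{theorem}\label{theo:transport}
Let $\Omega$ be any smooth domain and let $\mu$ be as above.
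\begin{itemize}
\item[(i)] The restriction of $\mu$ to $\{\zeta\neq0,\ E>0\}$ is carried by the sets $\{E=(2n+1)|\zeta|\}$, $n\in\N$.
\item[(ii)] For every $n\in\N$,
\begin{equation}\label{eq:transport}
\big(\partial_t\pm(2n+1)Z\big)\mu_n^\pm=0\qquad\mbox{on}\quad\R\times\widetilde\Omega\times(0,\infty).
\end{equation}
That is, $\int(\partial_tk\pm(2n+1)Zk)\,d\mu_n^\pm=0$ for all $k\in C_c^\infty(\R\times\widetilde\Omega\times(0,\infty))$.
\end{itemize}
\end{theorem}

Away from the boundary this picture is familiar, see \cite{FF} for groups of Heisenberg type and \cite{CHT,AR} for stationary problems on contact manifolds. What is new is the validity of \eqref{eq:transport} across $\Gamma$. It says that the flux of $\mu_n^+$ which reaches $x\in\Gin$ at time $t$ leaves $\beta(x)$ at the same time, without loss and with the same $n$ and $E$. For a sequence of eigenfunctions, $\mu$ does not depend on $t$, and each of the components $\mu_n^\pm$ is then invariant under the Reeb billiard wherever this flow is defined.

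The theorem makes no assertion about the part of $\mu$ on $\{\zeta=0\}$, or about mass which concentrates on $\partial\Omega$. We shall see that both are negligible for quantum ergodicity.

\section{The operator-valued symbol of the sub-Laplacian}\label{sec:symbol}

We first choose coordinates along a reflection arc. We then compute the spectrum of the symbol of $L$ in these coordinates, and show that solutions are negligible where their energy lies outside this spectrum.

\subsection{Adapted charts}

By a {\it chart} we mean a local diffeomorphism, not necessarily injective, from an open box of $\R^3_{r,s,y}$ into $M$, in which
$$
\theta=\kappa\,(dy-r\,ds),\qquad\kappa>0 .
$$
It is an {\it interior chart} if its image lies in $\Omega$, and $U$ then denotes the box. It is a {\it boundary chart} if the preimage of $\Omega$ is $\{r>0\}$, and $U$ then denotes the part $\{r\geq0\}$ of the box. All objects are pulled back to $U$ without change of notation. Interior charts exist around every point of $\Omega$ by Darboux's theorem.

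In a chart, we set
$$
X=\partial_r,\qquad Y=\partial_s+r\partial_y,\qquad f=1/\kappa .
$$
Then $(X,Y)$ is a frame of $D$ with $[X,Y]=\partial_y$ and $|d\theta(X,Y)|=\kappa$. Consequently
\begin{equation}\label{eq:Lchart}
L=-g^{11}X^2-g^{12}(XY+YX)-g^{22}Y^2+b_1X+b_2Y,\qquad\det(g^{ij})=f^2,
\end{equation}
with smooth real coefficients and $(g^{ij})$ positive definite. The contact vector field $V_k$ with Hamiltonian $\theta(V_k)=k$ is
\begin{equation}\label{eq:Vk}
V_k=fk\,\partial_y+Y(fk)\,X-X(fk)\,Y .
\end{equation}
It satisfies $\mathcal L_{V_k}\theta=(Zk)\theta$, and $V_1=Z$. In particular,
\begin{equation}\label{eq:Vkr}
V_kr=\partial_s(fk)\quad\mbox{and}\quad Zr=\partial_sf\qquad\mbox{on }\{r=0\}.
\end{equation}

\begin{lemma}\label{lem:chart}
Let $x_0\in\Gin$ and $S=S(x_0)$. There is a boundary chart defined near $\{0\}\times[0,S]\times\{0\}$ which sends $(0,s,0)$ to $\gamma_{x_0}(s)$ and has the following properties.
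\begin{enumerate}
\item The function $f_0(s)=f(0,s,0)$ satisfies $f_0(0)=f_0(S)=1$, $f_0<1$ on $(0,S)$, and $f_0'(0)<0<f_0'(S)$.
\item The map $\beta$ sends a boundary point near $(0,0,0)$ to the boundary point near $(0,S,0)$ which has the same values of $y$ and $\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\beta(x_0)\neq x_0$, the field $W$ does not vanish on $\gamma_{x_0}$. Choose a curve $c(y)$ in $\partial\Omega$ with $c(0)=x_0$ and $\theta(c')=1$, and parametrize the boundary by $(s,y)\mapsto\gamma_{c(y)}(s)$. By \eqref{eq:W} and Cartan's formula, the pull-back $\theta_\partial$ of $\theta$ to $\partial\Omega$ satisfies
\begin{equation}\label{eq:holonomy}
\mathcal L_W\theta_\partial=-(Z\rho)\,\theta_\partial .
\end{equation}
Therefore $\theta_\partial=\kappa\,dy$ with $\kappa=\exp(-h_{c(y)}(s))$.

We extend the parametrization by the flow of $\nabla\rho$, whose time is denoted by $r'$. As $\theta(\partial_{r'})=0$, we can write $\theta=\kappa(dy-r\,ds)$ with a function $r$ which vanishes for $r'=0$. On the boundary,
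$$
\kappa\,\partial_{r'}r=d\theta(W,\nabla\rho)=|\nabla\rho|^2>0,
$$
so $r$ can replace $r'$ as a coordinate. We have $f_0=\exp h_{x_0}$, which gives (1). Along each leaf, $\beta$ is the first return of $\kappa$ to its initial value, and (2) follows from (1) and the implicit function theorem.
\end{proof}

\subsection{The symbol and its spectrum}

We denote by $\|\cdot\|$ the $L^2$ norm. For $j=1,2$, we denote by $\|w\|_j$ the sum of the norms $\|Bw\|$, where $B$ runs over the products of at most $j$ factors $\eps X$ or $\eps Y$. Note that $\|\eps^2\partial_yw\|\leq\|w\|_2$.

For $p\in U$, let $L_p$ be the second-order part of \eqref{eq:Lchart} with the $g^{ij}$ frozen at $p$. Let $\sigma$ and $\eta$ be the Fourier variables corresponding to $\eps D_s$ and $\eps^2D_y$, and set $r=\eps\varrho$. Then $\eps^2L_p$ becomes
$$
H_p(\sigma,\eta)=g^{11}(p)D_\varrho^2+g^{12}(p)(D_\varrho\,q+q\,D_\varrho)+g^{22}(p)\,q^2,\qquad q=\sigma+\eta\varrho .
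$$
This operator acts on $L^2(\R)$ for an interior chart, and on $L^2(0,\infty)$ with Dirichlet condition for a boundary chart. It plays the role of the symbol $H(\lambda)$ of~\cite{FF}.

Let $\Lambda_0(\xi)<\Lambda_1(\xi)<\cdots$ be the eigenvalues of $D_\varrho^2+(\varrho-\xi)^2$ on $(0,\infty)$ with Dirichlet condition. They are simple and continuous in $\xi$. By the min-max principle,
\begin{equation}\label{eq:bands}
\Lambda_m(\xi)\geq2m+1,\qquad\lim_{\xi\to+\infty}\Lambda_m(\xi)=2m+1,\qquad\lim_{\xi\to-\infty}\Lambda_m(\xi)=+\infty .
\end{equation}
We use these limits to define $\Lambda_m(\pm\infty)$.

\begin{lemma}\label{lem:model}
\begin{enumerate}
\item For $w$ smooth and rapidly decreasing, and vanishing on $\{r=0\}$ in the boundary case, we have $\|w\|_2\leq C(\|\eps^2L_pw\|+\|w\|)$.
\item For $\eta>0$, the spectrum $\Sp(p,\sigma,\eta)$ of $H_p(\sigma,\eta)$ consists of the numbers $(2m+1)\eta f(p)$, $m\in\N$, in the interior case. In the boundary case it consists of the numbers
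\begin{equation}\label{eq:xi}
\eta f(p)\Lambda_m(\xi),\quad m\in\N,\qquad\mbox{where}\quad\xi=\xi(p,\sigma,\eta)=-\sigma\Big(\frac{f(p)}{g^{11}(p)\,\eta}\Big)^{1/2}.
\end{equation}
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{app:model}. The formulas in (2) also define $\Sp(p,\sigma,\eta)$ for $\sigma=\pm\infty$.

If $w$ is supported in a set of diameter $\delta$ containing $p$, then
\begin{equation}\label{eq:freeze}
\|\eps^2(L-L_p)w\|\leq C(\delta+\eps)\|w\|_2 .
\end{equation}
Let $u$ be a finite linear combination of Dirichlet eigenfunctions. It is smooth on $U$, since $\{r=0\}$ is non-characteristic. Lemma~\ref{lem:model}~(1), the bound \eqref{eq:freeze}, a partition of unity and the identity $\|\nabla u\|^2=(Lu,u)$ give, for small $\eps$,
\begin{equation}\label{eq:H2}
\|\chi u\|_2\leq C_\chi\big(\|\eps^2Lu\|_{L^2(\Omega)}+\|u\|_{L^2(\Omega)}\big),\qquad\chi\in C_c^\infty(U).
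\end{equation}
In a boundary chart, the elements of $C_c^\infty(U)$ are not required to vanish on $\{r=0\}$.

\subsection{Tangential operators and localization on the spectrum}

Let $\mathcal A$ be the set of smooth functions $a(x,\sigma,\eta)$ on $U\times\R\times(0,\infty)$ which are compactly supported in $(x,\eta)$ and satisfy $\partial_\sigma a=0$ for large $|\sigma|$. Supports and neighbourhoods are understood in the space
$$
U\times[-\infty,+\infty]\times(0,\infty).
$$
Compact subsets of this space admit cut-off functions and partitions of unity in $\mathcal A$. We set
$$
\Op(a)=a(x,\eps D_s,\eps^2D_y),
$$
with the standard quantization and with $r$ as a parameter.

After the change of variable $y=\eps y'$, these are ordinary semi-classical operators whose symbols are bounded together with all their derivatives. By \cite[Chapter~4]{Zw}, they are uniformly bounded on~$L^2$, their commutators with smooth coefficients are $O(\eps)$, and a product of two of them with disjoint supports is $O(\eps^\infty)$. The same applies to the Fourier multipliers used below. All these operators preserve the Dirichlet condition and the support in $r$. Since
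$$
[X,\Op(a)]=\Op(Xa),\qquad[Y,\Op(a)]=\Op(Ya),
$$
the three properties just listed also hold for the norm $\|\cdot\|_2$. In particular, if $a'\in\mathcal A$ equals $1$ near $\supp a$, then
\begin{equation}\label{eq:comm}
\big\|[\eps^2L,\Op(a)]w\big\|\leq C\eps\,\|\Op(a')w\|_2+O(\eps^\infty)\|w\|_2 .
\end{equation}

We fix $\chi_0\in C_c^\infty(U)$ equal to $1$ near the compact part of $U$ in which we work. For a function $u$ on $\Omega$, the notation $\Op(a)u$ stands for $\Op(a)(\chi_0u)$. We extend the coefficients of $L$ from $\supp\chi_0$ to~$\R^3$, so that they are constant outside a compact set and $(g^{ij})$ remains positive definite.

\begin{proposition}\label{prop:off}
Let $E_0>0$, and let $\mathcal K$ be a compact subset of $U\times[-\infty,+\infty]\times(0,\infty)$, contained in $\{r=0\}$ if the chart is a boundary chart. Assume that $E_0\notin\Sp(p,\sigma,\eta)$ for all $(p,\sigma,\eta)\in\mathcal K$. Then there are a neighbourhood $\mathcal N$ of $\mathcal K$ and $\delta>0$ such that
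$$
\|\Op(a)u\|_2=O(\eps^\infty)\,\|u\|_{L^2(\Omega)}
$$
for every $a\in\mathcal A$ supported in $\mathcal N$, uniformly for $u$ in the range of ${\bf 1}_{[E_0-\delta,E_0+\delta]}(\eps^2L)$.
\end{proposition}

\begin{proof}
By a partition of unity, we may assume that $\mathcal K$ is a single point $(p,\sigma_0,\eta_0)$. By Lemma~\ref{lem:model}~(2) and \eqref{eq:bands}, there is an open neighbourhood $\mathcal V$ of $(\sigma_0,\eta_0)$ on which the distance from $E_0$ to $\Sp(p,\sigma,\eta)$ is bounded below. Plancherel's formula and Lemma~\ref{lem:model}~(1) then give
\begin{equation}\label{eq:gap}
\|w\|_2\leq C\|(\eps^2L_p-E_0)w\|
\end{equation}
for all $w$ as in that lemma whose frequencies $(\sigma,\eta)$ lie in $\mathcal V$. We take $\mathcal N=B\times\mathcal V$, where $B$ is a neighbourhood of $p$ in $U$ of diameter $\delta$.

Suppose first that $u$ is a normalized eigenfunction, with $\eps^2Lu=Eu$ and $|E-E_0|\leq\delta$. The function $w=\Op(a)u$ is supported in $B$. By \eqref{eq:H2}, its frequencies lie in $\mathcal V$ up to an error which is $O(\eps^\infty)$ for $\|\cdot\|_2$. Hence \eqref{eq:gap} and \eqref{eq:freeze} yield
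$$
\|w\|_2\leq C\|(\eps^2L-E)w\|+C(\delta+\eps)\|w\|_2+O(\eps^\infty),
$$
with $C$ independent of $a$ and $\delta$. We fix $\delta$ so small that the second term can be absorbed. Since $\Op(a)[\eps^2L,\chi_0]u=O(\eps^\infty)$, we deduce from \eqref{eq:comm} that
$$
\|\Op(a)u\|_2\leq C_a\,\eps\,\|\Op(a')u\|_2+O(\eps^\infty),
$$
for any $a'\in\mathcal A$ supported in $\mathcal N$ and equal to $1$ near $\supp a$. Iterating this inequality, and using \eqref{eq:H2} at the last step, we obtain $\|\Op(a)u\|_2=O(\eps^\infty)$.

By \eqref{eq:Weyl}, a general $u$ is a combination of $O(\eps^{-4})$ such eigenfunctions, and the result follows from the Cauchy--Schwarz inequality.
\end{proof}

\section{Proof of Theorem~\ref{theo:transport}}\label{sec:proof}

Replacing $u^\eps(t)$ by $\overline{u^\eps(-t)}$ changes $(t,\zeta)$ into $(-t,-\zeta)$, so we only consider $\zeta>0$. The statements are local in $E$. We fix $E_0>0$ and a real function $\vartheta\in C_c^\infty((E_0-\delta,E_0+\delta))$, where $\delta<E_0/2$ will be chosen later. In a chart, we shall study families of the form
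\begin{equation}\label{eq:v}
v=\psi(\eps^2D_y)\,\Theta(s,\eps D_s)\,\chi_0\,\vartheta(\eps^2L)u^\eps,\qquad\psi\in C_c^\infty((0,\infty);\R),
\end{equation}
on $\R\times Q$, where $Q$ is open and relatively compact in $U$. There are two cases.
\begin{itemize}
\item In an interior chart, $\Theta=1$.
\item In a boundary chart, $Q=[0,\delta)\times I\times(-\delta,\delta)$ for an open interval $I$. The function $\Theta(s,\sigma)$ is smooth and real, it vanishes for $s$ outside a compact subset of $I$, and $\partial_\sigma\Theta=0$ for large~$|\sigma|$. Then $v$ is compactly supported in $s\in I$, so that test functions need no cut-off in $s$.
\end{itemize}

From now on, the norms include an integration in $t$. Let $\chi\in C_c^\infty(\R\times Q)$. By \eqref{eq:H2}, $\|\chi v\|_2=O(1)$. The frequencies $(E,\eta)$ of $v$ lie in a fixed compact subset of $(0,\infty)^2$. Choosing $\Psi_0\in C_c^\infty((0,\infty)^2)$ equal to $1$ near this set, we have
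\begin{equation}\label{eq:freq}
\chi v=\Psi_0(-\eps^2D_t,\eps^2D_y)\chi v+O(\eps^\infty)
\end{equation}
for the norm $\|\cdot\|_2$, and this relation may be differentiated in $t$ and $y$. We also fix a function $\omega\in C_c^\infty((-1,1);[0,1])$ equal to $1$ on $[-\frac12,\frac12]$.

\subsection{A balance law}\label{sec:balance}

Throughout this subsection we assume that
\begin{equation}\label{eq:F}
F:=(L+D_t)v\quad\mbox{is bounded in }L^2_{\rm loc}(\R\times Q).
\end{equation}
This will be checked for the cut-offs that we use. After extraction of a subsequence, we have weak limits on $\R\times Q$, boundary included:
$$
|v|^2\,dx\,dt\rightharpoonup\nu,\qquad\Re(-i\eps^2Zv\;\bar v)\,dx\,dt\rightharpoonup\nu_1,\qquad\eps^2|\nabla v|^2\,dx\,dt\rightharpoonup\nu_2 .
$$
For real $\chi\in C_c^\infty(\R\times Q)$, formula \eqref{eq:Vk} with $k=1$ and assumption \eqref{eq:F} give
$$
\int\chi^2d\nu_1=\lim\Re(f\eps^2D_y\chi v,\chi v),\qquad
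\int\chi^2d\nu_2=\lim(\eps^2L\chi v,\chi v)=\lim(-\eps^2D_t\chi v,\chi v).
$$
In view of \eqref{eq:freq}, it follows that
\begin{equation}\label{eq:compare}
|\nu_1|\leq C\nu,\qquad C^{-1}\nu\leq\nu_2\leq C\nu .
\end{equation}
It also follows that, away from the boundary, $\nu_1$ and $\nu_2$ are the $(t,x)$-marginals of $\zeta\mu_v$ and $E\mu_v$, where $\mu_v$ is the semi-classical measure of $v$.

\subsubsection{Contact vector fields as observables}
For real $k\in C_c^\infty(\R\times Q)$, we set $A_k=V_k+\frac12{\rm div}V_k$. By \eqref{eq:Vk}, the operator $-i\eps^2A_k$ is equal to $kf\eps^2D_y$ plus a term of size $\eps$. This term is the counterpart of the corrector $\sigma_1$ of~\cite{FF}.

The flow of $V_k$ preserves $D$ and dilates its area form at the rate $Zk$. Therefore
\begin{equation}\label{eq:Lie}
\mathcal L_{V_k}g^*=-(Zk)\,g^*+T_k,
\end{equation}
where $T_k$ is a section of the symmetric square of $D$ whose $g$-trace is zero.

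\begin{lemma}\label{lem:Rellich}
Write $dx=dr\,dA$ on $\{r=0\}$. Then
\begin{multline}\label{eq:Rellich}
(-i\eps^2A_{\partial_tk}v,v)+\eps^2\iint\big((Zk)|\nabla v|^2-T_k(dv,d\bar v)\big)\,dx\,dt\\
+\eps^2\iint_{r=0}(V_kr)\,|\nabla v|^2\,dA\,dt=2\eps^2\,\Re(F,A_kv)+O(\eps).
\end{multline}
The boundary integral is absent in an interior chart.
\end{lemma}

\begin{proof}
We first work at a fixed time, with $V=V_k$. We have
$$
V|\nabla v|^2=(\mathcal L_Vg^*)(dv,d\bar v)+2\,\Re g^*(dv,d(V\bar v)),
$$
and $dv=(\partial_rv)\,dr$ on $\{r=0\}$. Integrating by parts, we obtain
$$
2\,\Re(Lv,A_kv)=-\int(\mathcal L_Vg^*)(dv,d\bar v)\,dx+\int_{r=0}(Vr)|\nabla v|^2dA+\Re\int\bar v\,g^*(dv,d\,{\rm div}V)\,dx .
$$
The last term is $O(\eps^{-1})$. Next, $A_k$ is skew-symmetric on functions which vanish on the boundary, and $\partial_tv=-i(Lv-F)$. Hence
$$
\frac d{dt}(-i\eps^2A_kv,v)=(-i\eps^2A_{\partial_tk}v,v)+2\eps^2\,\Re(Lv-F,A_kv).
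$$
It remains to integrate in $t$ and to use \eqref{eq:Lie}.
\end{proof}

\subsubsection{The boundary layer}

\begin{lemma}\label{lem:layer}
In a boundary chart, for all $\chi\in C_c^\infty(\R\times Q)$ and $R>0$,
$$
\iint_{r\leq R\eps}\big(|\chi v|^2+\eps^2|\nabla(\chi v)|^2\big)\,dx\,dt\longrightarrow0 .
$$
\end{lemma}

\begin{proof}
We apply \eqref{eq:Rellich} with $k=\kappa\,s\,k_1(t,r,y)$, where $k_1\geq0$ is compactly supported. By \eqref{eq:Vkr}, $V_kr=k_1$ on the boundary. All the terms of \eqref{eq:Rellich} other than the boundary integral are bounded, and $|\nabla v|^2=g^{11}|\partial_rv|^2$ on the boundary. Therefore
\begin{equation}\label{eq:trace}
\big\|\eps\partial_r(\chi v)|_{r=0}\big\|_{L^2(dt\,ds\,dy)}=O(1).
\end{equation}

Let $K$ be large. By \eqref{eq:freq}, $\chi v=w+w'+O(\eps^\infty)$, where
$$
w=\omega(\eps D_s/K)\,\Psi_0\,\chi v,\qquad w'=\big(1-\omega(\eps D_s/K)\big)\Psi_0\,\chi v .
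$$
For fixed $r$, the operator $-i\eps Y$ is the Fourier multiplier by $\sigma+r\eta/\eps$. If $r\leq R\eps$, this multiplier has modulus at least $K/2-CR$ on the frequencies of $w'$. Thus
\begin{equation}\label{eq:high}
\|w'\|_{L^2(r\leq R\eps)}\leq C\,(K/2-CR)^{-1},
\end{equation}
with $C$ independent of $K$ and $\eps$.

We turn to $w$, with $K$ fixed. Set $P=\eps^2(L+D_t)$. Then $\|Pw\|=O(\eps)$, by \eqref{eq:F} and the commutator estimates. Let $|\cdot|_r$ denote the norm of $L^2(dt\,ds\,dy)$ at height $r$. For $r\leq R\eps$, the operators $\eps Y$, $\eps^2\partial_y$ and $\eps^2\partial_t$ are uniformly bounded on the frequencies of $w$. Solving \eqref{eq:Lchart} for the second derivative in $r$, we get
$$
|\eps^2\partial_r^2w|_r\leq C\big(|w|_r+|\eps\partial_rw|_r+|Pw|_r\big),\qquad0\leq r\leq R\eps .
$$
We have $|w|_0=0$, and $|\eps\partial_rw|_0=O(1)$ by \eqref{eq:trace}. Gronwall's lemma gives
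$$
\sup_{r\leq R\eps}|w|_r\leq C\Big(1+\eps^{-1}\int_0^{R\eps}|Pw|_r\,dr\Big)\leq C\big(1+\eps^{-1/2}\|Pw\|\big)=O(1).
$$
Hence $\|w\|^2_{L^2(r\leq R\eps)}=O(\eps)$. Together with \eqref{eq:high}, and letting $\eps\to0$ and then $K\to\infty$, this shows that $\|\chi v\|_{L^2(r\leq R\eps)}\to0$ for every $R$.

Finally, $w''=\omega(r/(2R\eps))\chi v$ is bounded for $\|\cdot\|_2$, tends to $0$ in $L^2$, and vanishes on the boundary. So $\|\eps\nabla w''\|^2=(\eps^2Lw'',w'')\to0$.
\end{proof}

\subsubsection{The off-diagonal terms}
The tensor $T_k$ couples distinct Landau levels. The next lemma shows that it does not contribute to the limit, even at the boundary.

\begin{lemma}\label{lem:traceless}
Let $T$ be a smooth real section of the symmetric square of $D$, with zero $g$-trace and with compact support in $\R\times Q$. Then $\eps^2\iint T(dv,d\bar v)\,dx\,dt\to0$.
\end{lemma}

\begin{proof}
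Let $\chi\in C_c^\infty(\R\times Q)$ be equal to $1$ near $\supp T$. We set $v'=\chi v$ in an interior chart and $v'=(1-\omega(r/\eps))\chi v$ in a boundary chart. Then $v'$ is compactly supported away from the boundary. By \eqref{eq:F} and Lemma~\ref{lem:layer},
$$
\|v'\|_2=O(1),\qquad\|v'-\chi v\|_1\to0,\qquad\|Pv'\|\to0,
$$
where again $P=\eps^2(L+D_t)$.

Let $(X_1,X_2)$ be an orthonormal frame of $D$ with the same orientation as $(X,Y)$, so that $[X_1,X_2]=f\partial_y$ modulo $D$. We set $N_\pm=X_1\pm iX_2$ and $w_\pm=\eps N_\pm v'$. Since
$$
N_+v'\;\overline{N_-v'}=|X_1v'|^2-|X_2v'|^2+2i\,\Re\big(X_1v'\,\overline{X_2v'}\big),
$$
it is enough to prove that $(w_+,f\tau w_-)\to0$ for every complex $\tau\in C_c^\infty(\R\times Q)$.

We have $[L,N_\pm]=\pm2fD_yN_\pm$ modulo operators of order at most two in $X$ and $Y$. Hence
\begin{equation}\label{eq:ladder}
Pw_\pm=\pm2f\eps^2D_yw_\pm+\eps N_\pm Pv'+O_{L^2}(\eps).
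\end{equation}
Let $B=\tau\,b(\eps^2D_y)$, where $b\in C_c^\infty((0,\infty))$ is real and equal to $1/\eta$ near the $\eta$-support of $\Psi_0$. Since $\|w_\pm\|_1=O(1)$, an integration by parts gives
$$
(Pw_+,Bw_-)-(w_+,BPw_-)=(w_+,[P,B]w_-)=O(\eps).
$$
We insert \eqref{eq:ladder} in the left-hand side. The terms containing $\eps N_\pm Pv'$ tend to $0$, after one more integration by parts. By \eqref{eq:freq}, the two main terms add up to $4(w_+,f\tau w_-)+o(1)$. This proves the lemma.
\end{proof}

We can now pass to the limit in \eqref{eq:Rellich}.

\begin{proposition}\label{prop:balance}
Assume \eqref{eq:F}, and let $k\in C_c^\infty(\R\times Q)$ be real. In a boundary chart, assume also that $\partial_s(fk)=0$ on the part of $\{r=0\}$ which meets the $s$-support of $\Theta$. Then
\begin{equation}\label{eq:balance}
\Big|\int\partial_tk\,d\nu_1+\int Zk\,d\nu_2\Big|\leq C\,\limsup_{\eps\to0}\|F\|_{L^2(\supp k)}\;\Big(\int k^2d\nu\Big)^{1/2},
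\end{equation}
with $C$ independent of $k$.
\end{proposition}

\begin{proof}
The boundary integral in \eqref{eq:Rellich} vanishes by \eqref{eq:Vkr}, and the term in $T_k$ tends to $0$ by Lemma~\ref{lem:traceless}. Moreover, $\eps^2A_kv=f\eps^2\partial_y(kv)+O(\eps)$ in $L^2$. Applied to $\partial_tk$, this shows that the first term of \eqref{eq:Rellich}, which is real, tends to $\int\partial_tk\,d\nu_1$. Together with \eqref{eq:freq}, it also gives $\|\eps^2A_kv\|\leq C\|kv\|+o(1)$, which bounds the right-hand side.
\end{proof}

\subsection{Proof of (i), and of (ii) inside $\Omega$}\label{sec:interior}

We use an interior chart around a point $p\in\Omega$. On the support of $\mu$, the frequency $\eta$ is equal to $\kappa\zeta$.

Let $\zeta_0>0$ be such that $E_0/\zeta_0$ is not an odd integer. Proposition~\ref{prop:off} applies to the set $\mathcal K=\{p\}\times[-\infty,+\infty]\times\{\kappa(p)\zeta_0\}$. Taking $a$ independent of $\sigma$, we see that $\mu$ vanishes for $(x,\zeta,E)$ near $(p,\zeta_0,E_0)$. This proves (i).

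Now fix $n\in\N$. In \eqref{eq:v}, we choose $\psi$ equal to $1$ near $\kappa(p)E_0/(2n+1)$ and equal to $0$ near all the numbers $\kappa(p)E_0/(2m+1)$ with $m\neq n$. We apply Proposition~\ref{prop:off} to $\{p\}\times[-\infty,+\infty]\times\supp\psi'$. The commutator $[L,\psi(\eps^2D_y)]$ is microlocalized in $\supp\psi'$. Hence $F=O(\eps^\infty)$ locally on $\R\times Q$, provided that $\delta$ and the neighbourhood $Q$ of $p$ are small. By (i), after shrinking them further, we have $\mu_v=\vartheta(E)^2\mu_n^+$ over $Q$. Proposition~\ref{prop:balance} gives
$$
\int\frac{E\,\vartheta(E)^2}{2n+1}\,\big(\partial_tk+(2n+1)Zk\big)\,d\mu_n^+=0 .
$$
As $k$ and $\vartheta$ are arbitrary, \eqref{eq:transport} holds on $\R\times\Omega\times(0,\infty)$.

\subsection{Proof of (ii) across $\Gamma$}

We fix $n\in\N$ and $x_0\in\Gin$, and use the chart of Lemma~\ref{lem:chart}. Let $\Gamma_0$ be a small neighbourhood of $x_0$ in $\Gin$. The functions $(y,\kappa)$ are coordinates on $\Gamma_0$, and they take the same values at $b\in\Gamma_0$ and at $\beta(b)$.

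Consider a small collar $\Gamma_0\times(-z_0,z_0)$. Its two halves are neighbourhoods in $U$ of $(0,0,0)$ and of $(0,S,0)$, on which $Zr\neq0$. In the variables $(t',b,E,z)$, where $t'=t-z/(2n+1)$, Section~\ref{sec:interior} shows that
\begin{equation}\label{eq:flux}
\mu_n^+=j_-\otimes dz\quad\mbox{for }z<0,\qquad\mu_n^+=j_+\otimes dz\quad\mbox{for }z>0,
\end{equation}
for two Radon measures $j_\pm$ on $\R\times\Gamma_0\times(0,\infty)$. We have to prove that $j_+=j_-$ near $\R\times\{x_0\}\times\{E_0\}$.

\subsubsection{Isolating the $n$-th band}
Choose $s_1>0$ small and set
$$
I=(-s_1,S+s_1),\qquad I_*=(-s_1,s_1)\cup(S-s_1,S+s_1),
$$
so that $f_0>1$ on $\overline I\setminus[0,S]$ and $f_0'\neq0$ on $\overline{I_*}$. Let $\eta_0=E_0/(2n+1)$. By \eqref{eq:xi}, the energy $E_0$ belongs to $\Sp((0,s,0),\sigma,\eta_0)$ exactly when $(s,\sigma)$ lies in one of the sets
$$
\mathcal C_m=\Big\{(s,\sigma)\in\overline I\times[-\infty,+\infty]:\ f_0(s)\,\Lambda_m\big(\xi((0,s,0),\sigma,\eta_0)\big)=2n+1\Big\},\qquad m\in\N .
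$$
By \eqref{eq:bands}, these sets are compact, they avoid $\{\sigma=+\infty\}$, and they are empty for large $m$. They are pairwise disjoint, because the numbers $\Lambda_m(\xi)$ are distinct for each $\xi\in(-\infty,+\infty]$. Since $\Lambda_n\geq2n+1$, the set $\mathcal C_n$ lies over $[0,S]$. It meets $\{\sigma=-\infty\}$ exactly at $s=0$ and $s=S$.

We can therefore choose the function $\Theta$ in \eqref{eq:v} with the following properties:
\begin{itemize}
\item $\Theta=1$ near $\mathcal C_n$, and $\Theta=0$ near $\mathcal C_m$ for all $m\neq n$;
\item $\Theta(\cdot,+\infty)=0$, and $\Theta(\cdot,-\infty)$ is compactly supported in $I_*$.
\end{itemize}
The set
$$
\mathcal K=\big\{((0,s,0),\sigma,\eta_0):\ (s,\sigma)\in\supp d\Theta\big\}
$$
satisfies the assumptions of Proposition~\ref{prop:off}, which provides a neighbourhood $\mathcal N$ and an energy window. By compactness, we can take $\delta<\eta_0/2$ so small that $[E_0-\delta,E_0+\delta]$ lies in this window and that the following conditions hold.
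\begin{itemize}
\item[(a)] All the points with $0\leq r\leq\delta$, $|y|\leq\delta$, $|\eta-\eta_0|\leq\delta$ and $(s,\sigma)\in\supp d\Theta$ belong to $\mathcal N$.
\item[(b)] $Zr\neq0$ on $Q\cap\{s\in I_*\}$.
\item[(c)] Let $x=(r,s,y)\in\overline Q$, $|\eta-\eta_0|\leq\delta$ and $|E-E_0|\leq\delta$, with $(2m+1)\eta f(x)=E$. If $m\neq n$, then $\Theta(s,-\infty)=0$. If $m=n$, then $\Theta(s,-\infty)=1$ and $x$ lies in the collar.
\end{itemize}
We let $\psi$ be any real function in $C_c^\infty((\eta_0-\delta,\eta_0+\delta))$.

Let us check \eqref{eq:F}. Write $u=\chi_0\vartheta(\eps^2L)u^\eps$. Locally on $\R\times Q$,
$$
F=[L,\psi(\eps^2D_y)]\,\Theta(s,\eps D_s)u+\psi(\eps^2D_y)\,[L,\Theta(s,\eps D_s)]u+O(\eps^\infty).
$$
The multiplier $\psi(\eps^2D_y)$ commutes with $X$ and $Y$, and its commutators with the coefficients of $L$ are $O(\eps^2)$. So the first term is $O(1)$. The commutator in the second term is microlocalized in $\supp d\Theta$. By (a) and Proposition~\ref{prop:off}, this term is $O(\eps^\infty)$. Hence \eqref{eq:F} holds, and the results of Section~\ref{sec:balance} are available.

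Next we identify $\mu_v$ in $\{r>0\}$. The symbol $\Theta(s,\sigma)-\Theta(s,-\infty)$ is supported in a half-line $\sigma\geq-K$. For $r\geq r_0>0$, $\sigma\geq-K-1$ and $\eta\geq\eta_0/2$, the symbol $\sigma+r\eta/\eps$ of $-i\eps Y$ is bounded below by $c/\eps$. The contribution of this difference to $v$ is bounded for $\|\cdot\|_1$, so it is $O(\eps)$ in $L^2_{\rm loc}(\{r\geq r_0\})$. Together with (i) and (c), this gives
\begin{equation}\label{eq:muv}
\mu_v=\psi(\kappa\zeta)^2\,\vartheta(E)^2\,\mu_n^+\qquad\mbox{over }Q\cap\{r>0\}.
\end{equation}

\subsubsection{No mass stays on the arc}
We claim that
\begin{equation}\label{eq:nomass}
\nu(\{r=0\})=0 .
\end{equation}
Suppose first that $\chi\in C_c^\infty(\R\times Q)$ is supported in $\{s\notin\supp\Theta(\cdot,-\infty)\}$. Then $\chi\Theta$ is compactly supported in $\sigma$, so that $\eps\partial_s(\chi v)$ is bounded in $L^2$. Since $\eps Y(\chi v)$ is bounded, so is $(r/\eps)\,\eps^2\partial_y(\chi v)$. By \eqref{eq:freq}, it follows that
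$$
\|\chi v\|_{L^2(r\geq R\eps)}\leq C/R+o(1).
$$
With Lemma~\ref{lem:layer}, we get $\chi v\to0$. Thus $\nu$ is carried by $\{s\in I_*\}$.

Now let $k_2(t,s,y)$ be a real test function, and apply Proposition~\ref{prop:balance} to
$$
k=r\,\omega(r/\alpha)\,k_2,\qquad0<\alpha<\delta/2 .
$$
This function vanishes on the boundary. Both $k$ and $\partial_tk$ are $O(\alpha)$. The function $Zk$ is uniformly bounded, and it converges pointwise to ${\bf 1}_{r=0}\,(Zr)\,k_2$ as $\alpha\to0$. Hence $\int_{r=0}(Zr)\,k_2\,d\nu_2=0$. By (b) and \eqref{eq:compare}, this proves \eqref{eq:nomass}.

\subsubsection{Equality of the fluxes}
Let $k_3(t,y)$ be a real test function supported in $\{|y|<\delta\}$, and set
$$
k=\kappa\,k_3(t,y)\,\omega(r/\alpha),\qquad0<\alpha<\delta/2 .
$$
Then $\partial_s(fk)=0$, so Proposition~\ref{prop:balance} applies. Let $\alpha\to0$. By \eqref{eq:nomass} and \eqref{eq:compare}, the right-hand side of \eqref{eq:balance} tends to $0$. So do all the terms on the left in which $\omega(r/\alpha)$ is not differentiated. In view of \eqref{eq:muv}, we are left with
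\begin{equation}\label{eq:last}
\lim_{\alpha\to0}\int G\;Z\big[\omega(r/\alpha)\big]\,d\mu_n^+=0,\qquad G=E\,\kappa\,k_3(t,y)\,\psi\Big(\frac{\kappa E}{2n+1}\Big)^2\vartheta(E)^2 .
\end{equation}
By (c), the integrand is supported in the collar. Along an orbit of the collar, the function $Z[\omega(r/\alpha)]$ is bounded in $L^1(dz)$ and concentrates at $z=0$. Its integral is $+1$ over $\{z<0\}$ and $-1$ over $\{z>0\}$. The function $G$ has the same limit on the two sides of $\Gamma$, by Lemma~\ref{lem:chart}~(2). Therefore \eqref{eq:flux} and \eqref{eq:last} give
$$
\int G\,dj_-=\int G\,dj_+ .
$$
The functions $t$, $y$, $\kappa E/(2n+1)$ and $E$ are coordinates on $\R\times\Gamma_0\times(0,\infty)$, and the cut-offs $k_3$, $\psi$ and $\vartheta$ are arbitrary within their prescribed supports. It follows that $j_+=j_-$ near $\R\times\{x_0\}\times\{E_0\}$. As $x_0$ and $E_0$ are arbitrary, Theorem~\ref{theo:transport} is proved.\qed

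\section{Averages of eigenfunctions and quantum ergodicity}\label{sec:QE}

We apply Theorem~\ref{theo:transport} to a vector-valued solution whose components are eigenfunctions.

\subsection{The measure of a set of eigenfunctions}

Let $\mathcal S$ be any set of indices, and let $\mathcal S_\eps=\{j\in\mathcal S:\ \eps^2\lambda_j\leq1\}$. We consider the $\ell^2$-valued data
$$
u_0^\eps=\eps^2\,(\varphi_j)_{j\in\mathcal S_\eps}.
$$
By \eqref{eq:heat},
\begin{equation}\label{eq:Linfty}
|u_0^\eps(x)|^2=\eps^4\sum_{j\in\mathcal S_\eps}|\varphi_j(x)|^2\leq\e\,\eps^4p^\Omega_{\eps^2}(x,x)\leq C,\qquad x\in\Omega .
\end{equation}
A translation in time multiplies each component of $u^\eps$ by a constant phase. So any semi-classical measure of $u^\eps$ has the form $\mu=dt\otimes\mu'$.

\begin{lemma}\label{lem:mixture}
The $x$-marginal of $\mu'$ is the weak limit of $|u_0^\eps|^2dx$ on $\overline\Omega$, and it has a bounded density. Moreover, $\mu'(\{E=0\})=\mu'(\{\zeta=0\})=0$.
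\end{lemma}

\begin{proof}
The time frequencies $E$ of $u^\eps$ lie in $[0,1]$. By \eqref{eq:H2}, $\hbar Vu_0^\eps$ is bounded in $L^2_{\rm loc}(\Omega)$ for every smooth vector field $V$. Hence no mass escapes to infinite frequencies. By \eqref{eq:Linfty}, no mass escapes to $\partial\Omega$, and the limit has a bounded density. By \eqref{eq:Weyl}, $\mu'(\{E<\delta\})\leq C\delta^2$, so that $\{E=0\}$ has no mass.

Let $\chi\in C_c^\infty(\Omega)$ be real and supported in a flow box of $Z$. For $R>0$, we set
$$
B_Rw(x)=\frac{\chi(x)}R\int_0^Rw(\e^{\eps^2zZ}x)\,dz .
$$
In the flow box, $B_R$ is the product of $\chi$ and of a Fourier multiplier at scale $\hbar$. The symbol of this multiplier is $R^{-1}\int_0^R\e^{iz\zeta}dz$, which equals $1$ at $\zeta=0$. Hence $\int_{\zeta=0}\chi^2d\mu'\leq\liminf\|B_Ru_0^\eps\|^2$. On the other hand, for small $\eps$, the estimates of Section~\ref{sec:known} give
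\begin{align*}
\|B_Ru_0^\eps\|^2&\leq\e\,\eps^4\sum_{j\geq1}\e^{-\eps^2\lambda_j}\|B_R\varphi_j\|^2\\
&=\frac{\e\,\eps^4}{R^2}\int_0^R\!\!\int_0^R\!\!\int_\Omega\chi(x)^2\,p^\Omega_{\eps^2}\big(\e^{\eps^2zZ}x,\e^{\eps^2z'Z}x\big)\,dx\,dz\,dz'\\
&\leq\frac C{R^2}\int_0^R\!\!\int_0^R\e^{-c|z-z'|}\,dz\,dz'\leq\frac CR .
\end{align*}
We conclude by letting $R\to\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:QE}}

By Lemma~\ref{lem:mixture} and Theorem~\ref{theo:transport}~(i), the measure $\mu'$ is the sum of its components on the sets $\{E=\pm(2n+1)\zeta>0\}$. The $x$-marginal of each component has the form $G_n^\pm\,d\vol$, with $G_n^\pm$ bounded. By Theorem~\ref{theo:transport}~(ii), $ZG_n^\pm=0$ in the sense of distributions on~$\widetilde\Omega$. By Proposition~\ref{prop:billiard}, the function $G_n^\pm$ is then invariant almost everywhere under the Reeb billiard. By ergodicity it is constant. Consequently, the weak limit of $|u_0^\eps|^2dx$ on $\overline\Omega$ is a constant multiple of $\vol$.

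Let $a\in C(\overline\Omega)$ be real, and set
$$
d_j=\int_\Omega a\,|\varphi_j|^2dx-\frac1{\vol(\Omega)}\int_\Omega a\,d\vol .
$$
Testing the weak limit against $a$ minus its mean value, we get $\eps^4\sum_{j\in\mathcal S_\eps}d_j\to0$. This holds along a subsequence of any sequence $\eps\to0$, hence as $\eps\to0$. We take successively $\mathcal S=\{j:d_j\geq0\}$ and $\mathcal S=\{j:d_j<0\}$. With \eqref{eq:Weyl}, we obtain
\begin{equation}\label{eq:Cesaro}
\frac1J\sum_{j\leq J}|d_j|\longrightarrow0\qquad\mbox{as }J\to\infty .
\end{equation}

Suppose now that the $\varphi_j$ are real. Then $\mu'$ is even in $\zeta$, so that its restrictions to $\{\zeta>0\}$ and $\{\zeta<0\}$ have the same $x$-marginal, which is a multiple of $\vol$. Let $A$ be as in the theorem; we may assume that it is self-adjoint. Since no mass lies at zero or infinite frequency, we have
$$
(Au_0^\eps,u_0^\eps)\longrightarrow\int a(x,\zeta\theta_x)\,d\mu' .
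$$
The preceding argument then gives \eqref{eq:Cesaro} when $d_j$ is the difference between $(A\varphi_j,\varphi_j)$ and its announced limit.

In both cases, \eqref{eq:Cesaro} implies that $d_j\to0$ along a set of density one. The usual diagonal argument over a countable dense family of observables (see \cite[Chapter~15]{Zw}) provides a single set $\mathcal J$ for all of them.\qed

\appendix

\section{Proof of Proposition~\ref{prop:billiard}}\label{app:billiard}

(1) For $x\in\Gin$, the function $h_x$ is negative on $(0,S(x))$ and has simple zeros at both ends. By the implicit function theorem, $\Gin$ is open, and $S$ and $\beta$ are smooth. Replacing $\theta$ by $-\theta$ reverses $Z$ and $W$, exchanges $\Gin$ and $\Gout$, and changes $\beta$ into its inverse. Hence $\Gout$ is open and $\beta$ is a diffeomorphism. By \eqref{eq:holonomy} and $\theta(W)=0$, we have
$$
(\beta^*\theta_\partial)_x=\e^{-h_x(S(x))}(\theta_\partial)_x=(\theta_\partial)_x .
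$$

By the same symmetry, it remains to show that $\Gin$ has full measure in $\{Z\rho<0\}$. Let $\varpi$ be the area form on $\partial\Omega$ defined by $\theta\wedge d\theta=d\rho\wedge\varpi$. Contracting this relation with $W$ and with $Z$, we find
$$
\iota_W\varpi=-\theta_\partial,\qquad d\theta_\partial=(Z\rho)\,\varpi,\qquad\mbox{whence}\quad\mathcal L_W\varpi=-(Z\rho)\,\varpi .
$$
The vector field $W+(Z\rho)\zeta\partial_\zeta$ therefore preserves the measure $|\varpi|\,d\zeta$ on $\partial\Omega\times(0,\infty)$. Its orbit starting from $(x,1)$ is
$$
s\longmapsto\Phi(x,s)=\big(\gamma_x(s),\e^{h_x(s)}\big),
$$
and the pull-back of $|\varpi|\,d\zeta$ by $\Phi$ is $|Z\rho(x)|\,|\varpi|\,ds$.

Let $N$ be the set of points $x$ such that $Z\rho(x)<0$ and $h_x<0$ on $(0,\infty)$. The map $\Phi$ is injective on $N\times(0,\infty)$, and its image lies in $\partial\Omega\times(0,1)$, which has finite measure. So $N$ is a null set.

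Let $N'$ be the set of points $x$ such that $Z\rho(x)<0$, $S(x)$ exists and $Z\rho(\beta(x))=0$. Then $\Phi(N'\times\R)$ is contained in $\Phi(\{Z\rho=0\}\times\R)$, which is a null set by Sard's theorem. Since $\Phi$ is a local diffeomorphism on $\{Z\rho<0\}\times\R$, the set $N'$ is null too.

\medskip

(2) The set $\Omega\cup\Gin\cup\Gout$ is a manifold whose boundary is the disjoint union of $\Gin$ and $\Gout$, and $Z$ is transverse to this boundary. Gluing along the collars given by $Z$ produces a smooth manifold. In the collar coordinates, $Z=\partial_z$. Moreover $\vol=|d\theta_\partial|\,dz$ on both sides of $\Gamma$, because $\iota_Z(\theta\wedge d\theta)=d\theta$ and $\beta$ preserves $d\theta_\partial$.

\medskip

(3) By symmetry, we only consider positive times. An orbit can stop in finite time for two reasons: it reaches $\partial\Omega\setminus\Gin$ after finitely many reflections, or it undergoes infinitely many reflections.

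The Jacobian of the map $(x,z)\mapsto\e^{zZ}x$ on $\partial\Omega\times\R$ is $|Z\rho(x)|$. By (1), it vanishes almost everywhere on $\{Z\rho\leq0\}\setminus\Gin$. Hence the points of $\Omega$ whose first impact lies outside $\Gin$ form a null set. An orbit of the first kind lies in this set at some rational time. Since the flow preserves $\vol$, such orbits fill a null set.

The first return map to $\Gamma$ is injective and preserves the finite measure $|d\theta_\partial|$, and the return time is positive. By Poincar\'e's recurrence theorem, the sum of the successive return times diverges at almost every point of $\Gamma$ which returns infinitely often. Hence the orbits of the second kind also fill a null set.\qed

\section{Proof of Lemma~\ref{lem:model}}\label{app:model}

(1) We write $H=H_p(\sigma,\eta)$, with $\sigma,\eta\in\R$. Let $w$ be a smooth rapidly decreasing function of~$\varrho$, which vanishes at $0$ in the boundary case. Since $[D_\varrho,q]=-i\eta$,
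$$
|\eta|\,\|w\|^2\leq\|D_\varrho w\|^2+\|qw\|^2\leq C\,(Hw,w).
$$
Therefore
$$
|\eta|\,\|w\|\leq C\|Hw\|,\qquad|\eta|\big(\|D_\varrho w\|^2+\|qw\|^2\big)\leq C\|Hw\|^2 .
$$
The function $qw$ satisfies the same boundary condition as $w$, and $[H,q]=-2i\eta(g^{11}D_\varrho+g^{12}q)$. It follows that
$$
\|D_\varrho qw\|^2+\|q^2w\|^2\leq C\,(Hqw,qw)\leq C\|Hw\|\,\|q^2w\|+C\|Hw\|^2 .
$$
Thus $q^2w$, $D_\varrho qw$ and $qD_\varrho w$ have norms at most $C\|Hw\|$. By the definition of $H$, so does $D_\varrho^2w$. The constants do not depend on $(\sigma,\eta)$, and (1) follows from Plancherel's formula.

\medskip

(2) Since $\det(g^{ij})=f^2$, we have
$$
H=g^{11}\Big(D_\varrho+\frac{g^{12}}{g^{11}}\,q\Big)^2+\frac{f^2}{g^{11}}\,q^2 ,
$$
where the coefficients are evaluated at $p$. Conjugation by a function of $\varrho$ of modulus one removes the term $g^{12}q/g^{11}$ and preserves the boundary condition. The dilation $\varrho=(g^{11}/(f\eta))^{1/2}\varrho'$ then transforms $H$ into
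$$
\eta f\,\big(D_{\varrho'}^2+(\varrho'-\xi)^2\big),
$$
with $\xi$ as in \eqref{eq:xi}. This gives the spectrum both on the line and on the half-line.\qed

\end{document}
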